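\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\PH}{\mathbb{P}\mathcal{H}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Tbar}{\overline{\mathcal{T}}}
\newcommand{\Levi}{\partial\bar\partial}
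\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\Mod}{Mod}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{Homotopy groups of strata of $k$-differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a Lefschetz theorem for the space of flat cone surfaces with prescribed winding numbers, in a range that depends only on the cone angles. Consequently, in every genus and for every $k$, each component of a projectivized stratum of $k$-differentials with four poles, or with seven singularities of order not divisible by $k$, has a framed mapping class group as its orbifold fundamental group. We also prove that the $K(\pi,1)$ conjecture of Kontsevich--Zorich, which is false as stated, holds for every stratum in a modified form: the space of marked twisted differentials with a given framing, with no residue conditions imposed, is contractible. Both results come from Morse theory for a Hodge norm on Teichm\"uller space.
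\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\ge1$, and let $P=\{p_1,\dots,p_n\}\subset S$ with $n\ge1$. Write $\cT$ for the Teichm\"uller space and $\Mod$ for the pure mapping class group of $(S,P)$. Fix real numbers $a=(a_1,\dots,a_n)$ with sum $2g-2$. Each $X\in\cT$ carries a flat conformal metric, unique up to scale, that behaves like $|z|^{a_i}|dz|$ at $p_i$. The winding numbers of curves in this metric define a class $\phi_X\in H^1(UT(S\setminus P);\R)$ on the unit tangent bundle. It takes the value $1$ on a fiber and $a_i+1$ on a small circle around $p_i$. We call any class $\phi$ with these values a \emph{framing of type $a$}. Its stabilizer $\Mod[\phi]$ is a \emph{framed mapping class group}, and acts on
\[
\cY_\phi=\{X\in\cT \mid \phi_X=\phi\}.
\]
The sets $\cY_\phi$ make up Veech's foliation of $\cT$ \cite{Veech}.

Strata arise from rational framings. Let $k\ge1$, let $\mu=(m_1,\dots,m_n)$ be integers with sum $k(2g-2)$, and let $\PH^k_\mu\subset\cM_{g,n}$ be the projectivized stratum of $k$-differentials with divisor $\sum m_ip_i$. Call $\phi$ a \emph{$k$-framing} if $k\phi$ is integral. The preimage of $\PH^k_\mu$ in $\cT$ is the disjoint union of the $\cY_\phi$ over all $k$-framings of type $\mu/k$.

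Consider the partitions of $\{1,\dots,n\}$ into blocks $I$ such that each sum $\sum_{i\in I}a_i$ is a nonnegative integer. Define the \emph{defect}
\[
d(a)=n-(\text{the largest number of blocks in such a partition}).
\]
For generic $a$ this is $n-1$.

\begin{maintheorem}\label{theorem:main}
For every framing $\phi$ of type $a$, the space $\cY_\phi$ is $(d(a)-3)$-connected. In particular it is nonempty if $d(a)\ge2$, connected if $d(a)\ge3$, and simply connected if $d(a)\ge4$.
\end{maintheorem}

\begin{maincor}\label{maincor}
Suppose $d=d(\mu/k)\ge4$. This holds if at least four of the $m_i$ are negative, or if at least seven of them are not nonnegative multiples of $k$. Then the components of $\PH^k_\mu$ correspond bijectively to the $\Mod$-orbits of $k$-framings of type $\mu/k$. For the component $\PH_\phi$ corresponding to $\phi$, the inclusion into $\cM_{g,n}$ induces an isomorphism
\[
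\pi_1^{orb}(\PH_\phi)\cong\Mod[\phi],
\]
and $\pi_i^{orb}(\PH_\phi)=0$ for $2\le i\le d-3$.
\end{maincor}

Our second theorem has no hypothesis on $g$, $k$ or $\mu$. Let $\Tbar$ be the augmented Teichm\"uller space of marked stable curves. A framing $\phi$ restricts to a framing $\phi_v$ on each component $X_v$ of a curve $X\in\Tbar$. At the two branches of the node obtained by pinching a curve $\gamma$, the orders are $\pm\phi(\gamma)-1$. When these differ, direct the corresponding edge of the dual graph from the larger order to the smaller. Set
\[
\cZ_\phi=\{X\in\Tbar \mid X_v\in\cY_{\phi_v}\text{ for all $v$, and the directed edges form no directed cycle}\}.
\]
For a $k$-framing, a point of $\cZ_\phi$ is a marked stable curve with a $k$-differential, up to scale, on each component. These are twisted differentials as in \cite{BCGGM,FP}, except that we impose no global residue condition, and no condition on residues or levels at the undirected nodes. The smooth curves in $\cZ_\phi$ are exactly the points of $\cY_\phi$.

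\begin{maintheorem}\label{theorem:twisted}
For every $k\ge1$ and every $k$-framing $\phi$, the space $\cZ_\phi$ is contractible.
\end{maintheorem}

\para{The conjecture of Kontsevich--Zorich}
Kontsevich and Zorich \cite{KZ} predicted that the components of strata of holomorphic abelian differentials are aspherical, with fundamental groups commensurable to mapping class groups. Calderon and Salter \cite{CS} found that the monodromy groups of the non-hyperelliptic components are framed mapping class groups when $g\ge5$. Salter \cite{Salter} proved that the monodromy is injective when there are enough simple zeroes; his hypothesis requires more than $g$ of them. Chen, Huang, Qiu and Yu \cite{CHQY} then showed that the principal stratum is not aspherical for $g\ge3$. Theorem \ref{theorem:main} shows that many strata do agree with a $K(\Mod[\phi],1)$ in a range of degrees. Theorem \ref{theorem:twisted} shows that every marked stratum becomes contractible once one adds the nodal differentials, including those that cannot be smoothed.

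\para{Limits of the results}
Holomorphic abelian strata have defect zero. They are covered by Theorem \ref{theorem:twisted}, but we do not compute their fundamental groups, so Corollary \ref{maincor} does not contain Salter's theorem. Some hypothesis on the defect is needed in Theorem \ref{theorem:main}. Take $g\ge2$ and $a=(s,s,g-1-s,g-1-s)$ with $s\notin\Z$, so that $d(a)=2$. A hyperelliptic involution exchanging $p_1$ with $p_2$ and $p_3$ with $p_4$ preserves a unique framing $\phi$. Its fixed set in $\cT$ has dimension $2g+1$ and is a component of $\cY_\phi$. Twists about curves bounding a one-holed torus preserve $\phi$ and carry this component to others.

\para{Overview of the argument}
Let $E(X)$ be the squared Hodge norm of $\phi_X-\phi\in H^1(S;\R)$, up to a constant. In Section \ref{S:energy} we show that $E$ always decreases at a definite rate in a certain Teichm\"uller direction. Hence the sets $\{E<\delta\}$ are contractible. They accumulate on $\cZ_\phi$ as $\delta\to0$, and this gives Theorem \ref{theorem:twisted} in Section \ref{S:twisted}.

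To reach $\cY_\phi$ itself, we confine the flow to a thick part of $\cT$, cut out by a function constructed in Section \ref{S:barrier}. This creates critical points on the boundary, and Section \ref{S:index} bounds their index from below. As the thick part grows, the critical points converge to stable curves. The residue theorem forces these curves to consist of translation surfaces, joined by components that sort the remaining marked points into blocks as above. Deformations of the latter components supply $d(a)-1$ negative directions.

\para{Related work}
Veech \cite{Veech} introduced the foliation and proved the submersion property that reappears in Lemma \ref{lemma:variation}; Ghazouani and Pirio \cite{GP} studied its leaves in genus one. Apisa, Bainbridge and Wang \cite{ABW} showed that the larger moduli spaces of dilation surfaces are classifying spaces for framed mapping class groups, and our use of affine connections follows their point of view. Components of $\PH^k_\mu$ were classified by Apisa and Aygun \cite{AA}. King and Qiu \cite{KQ,Qiu} computed fundamental groups for meromorphic quadratic differentials with simple zeroes. Tosteson \cite{Tosteson} and Chen and Larson \cite{CL} computed homology in a range when the number of simple zeroes is large compared to the genus. Bounding a Morse index by a Levi form is the method of Andreotti and Frankel \cite{AF} and Bott \cite{Bott}. Closures of leaves in $\Tbar$ were used to study isoperiodic foliations by Calsamiglia, Deroin and Francaviglia \cite{CDF}.

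\subsection{Notational conventions}
A tangent vector to $\cT$ at $X$ is represented by a Beltrami differential $\zeta$. It pairs with $q\in H^0(K_X^2(P))$ by $\pair{q,\zeta}=\int q\zeta\,dx\,dy$, and in this way we regard $\partial f$ as a quadratic differential. The Levi form of $f$ is written $\Levi f(\zeta)$. For holomorphic $1$-forms, $\|\beta\|^2=\frac i2\int\beta\wedge\bar\beta$. We put $N=3g-3+n$. When arguing with a sequence, we usually suppress its index and pass to subsequences without comment. The constants in $O(\cdot)$ and $\asymp$ are then independent of the index.

\section{The energy function}\label{S:energy}

A \emph{connection} on $X$ will mean a holomorphic connection on $K_X$ over $X\setminus P$, locally
\[
\nabla(b\,dz)=(b'-\eta b)\,dz^2,
\]
such that $\eta-a_i/z$ is holomorphic at $p_i$. Connections exist because $\sum a_i=2g-2$, and they form an affine space over $H^0(K_X)$. Each one maps $H^0(K_X)$ to $H^0(K_X^2(P))$. If $\omega$ is a multivalued parallel form, then
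\[
W_\nabla(\gamma)=\frac1{2\pi i}\int_\gamma d\log\omega(\dot\gamma)
\]
is a complex-valued framing of type $a$. Fix $\phi$, and put $p(\nabla)=2\pi i(W_\nabla-\phi)\in H^1(S;\C)$. Then $p(\nabla-\beta)=p(\nabla)+[\beta]$ for $\beta\in H^0(K_X)$. So there is exactly one connection $\nabla_X$ for which $W$ is real. For this connection $|\omega|$ is the flat metric, and $W=\phi_X$. Define $\alpha\in H^0(K_X)$, the connection $D$, and the \emph{energy} $E=E_\phi$ by
\[
p(\nabla_X)=[\bar\alpha-\alpha],\qquad D=\nabla_X-\alpha,\qquad E(X)=\|\alpha\|^2 .
\]
Thus $p(D)=[\bar\alpha]$ and $\cY_\phi=E^{-1}(0)$.

\begin{lemma}\label{lemma:variation}
Let $\beta_1,\dots,\beta_g$ be an orthonormal basis of $H^0(K_X)$. Then
\[
\partial E=-D\alpha,\qquad
\Levi E(\zeta)=\sum_l|\pair{D\beta_l,\zeta}|^2+\sum_l|\pair{\alpha\beta_l,\zeta}|^2 .
\]
If some $a_i\notin\Z_{\ge0}$, then $X\mapsto\phi_X$ is a submersion to the affine space of framings of type $a$.
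\end{lemma}

\begin{proof}
Take $\zeta$ smooth and supported away from $P$, and let $X_s$ be the surface defined by $s\zeta$. Choose a holomorphic family of connections $\nabla_s$ with $\nabla_0=D$, and put $p(s)=p(\nabla_s)$. Write the parallel forms as $h_s(dz+s\zeta\,d\bar z)$, and let $\psi=\partial_s\log h_s|_{s=0}$. Then $d\psi$ is a smooth closed form on $S$ representing $p'(0)$. Parallel forms are closed, which gives $\psi_{\bar z}=\zeta_z+\eta\zeta$. Integrating by parts,
\[
\tfrac i2\textstyle\int\beta\wedge p'(0)=-\pair{D\beta,\zeta}\qquad(\beta\in H^0(K_X)).
\]
Extend $\beta_l$ to the class $\beta_l(s)\in H^{1,0}(X_s)$ with $\beta_l(s)-\beta_l\in H^{0,1}(X)$. The function $f_l(s)=\frac i2\int\beta_l(s)\wedge p(s)$ is holomorphic, and equals the inner product of $\beta_l(s)$ with $\alpha(X_s)$. Since $p(0)\in H^{0,1}(X)$, we have $f_l'(0)=-\pair{D\beta_l,\zeta}$. Rauch's formula $\frac i2\int\beta_m\wedge\beta_l'(0)=\pair{\beta_m\beta_l,\zeta}$ gives
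\[
\Big\|\sum_l c_l\beta_l(s)\Big\|^2=|c|^2-|s|^2\sum_m\Big|\Big\langle\beta_m\sum_lc_l\beta_l,\zeta\Big\rangle\Big|^2+O(|s|^3).
\]
Now $E(X_s)$ is the squared norm of $f(s)$ for the dual Hermitian form, and $\alpha=\sum\overline{f_l(0)}\beta_l$. So
\[
E(X_s)=|f(s)|^2+|s|^2\sum_m|\pair{\alpha\beta_m,\zeta}|^2+O(|s|^3),
\]
and both formulas follow. For the last claim take $\phi=\phi_X$. The map $\zeta\mapsto f'(0)$ is onto unless $\nabla_X$ has a nonzero holomorphic parallel form, and such a form has order $a_i$ at $p_i$.
\end{proof}

\begin{proposition}\label{prop:descent}
If $\alpha\ne0$, then $dE(-\bar\alpha/\alpha)=-2E$. For every $\delta>0$, the open set $\cN_\delta=\{E<\delta\}\subset\cT$ is contractible.
\end{proposition}

\begin{proof}
Let $h=\log|\alpha/\omega|^2$, where $|\omega|$ is the flat metric. This is a single-valued function with finitely many logarithmic singularities, and $\nabla_X\alpha=\alpha\,\partial h$. By Stokes' theorem,
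\[
\pair{\nabla_X\alpha,\bar\alpha/\alpha}=\tfrac i2\textstyle\int dh\wedge\bar\alpha=0 .
\]
Hence $\partial E(\bar\alpha/\alpha)=\pair{\alpha^2,\bar\alpha/\alpha}=E$, which is the first claim.

By a partition of unity, there is a smooth vector field on $\{E>0\}$ of Teichm\"uller norm at most $2$ along which $dE\le-E$. Cut it off inside $\cN_{\delta/2}$. The Teichm\"uller metric is complete, so the flow exists for all time. It preserves $\cN_\delta$ and carries every compact set into $\cN_\delta$. So $\cN_\delta\to\cT$ is a weak equivalence.
\end{proof}

\section{Charts at the boundary}\label{S:charts}

Let $X_0$ be a stable pointed curve with nodes $e$ and components $v$. A \emph{chart} is a small polydisc carrying a versal deformation of $X_0$, with coordinates $(x,t)$ such that the family near $e$ is $zw=t_e$, $|z|,|w|\le2$. The annuli $|z|,|w|\le1$ are the \emph{collars}, and removing their interiors leaves one \emph{core} for each $v$. Let $\gamma_e$ be the positively oriented circle $|z|=1$, and write
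\[
t_e=e^{2\pi i\tau_e},\qquad L_e=-\log|t_e| .
\]
The $(x,\tau)$ are coordinates on an open subset of $\cT$.

On a collar we write $1$-forms as $b\,dz/z$, quadratic differentials as $q\,(dz/z)^2$, and connections as $b\mapsto zb'-\eta b$. The \emph{mean} of $b$, $q$ or $\eta$ is its constant Laurent coefficient. The mean of $\eta$ is $W_\nabla(\gamma_e)$. Exchanging $z$ and $w$ changes the signs of $b$ and $\eta$. For bounded holomorphic functions on $|z|,|w|\le2$, the mean of a product is the product of the means up to $O(|t_e|)$.

Tangent vectors will be written $\zeta=(\zeta_x,(\zeta_e))$ in the \emph{logarithmic frame} $\partial_x,\ t_e\partial_{t_e}$, and their convergence always refers to this frame. The dual bundle is the direct image of $K^2(P)$, where $K$ is the relative dualizing sheaf. A bounded section $q$ satisfies
\begin{equation}\label{eq:mean}
\pair{q,t_e\partial_{t_e}}=-\pi\cdot(\text{mean of $q$ on the collar $e$})+O(|t_e|);
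\end{equation}
see \cite{Masur,HK}.

Choose a symplectic basis $A_l,B_l$ of $H_1(S;\Z)$ such that the span of the $A_l$ contains every $\gamma_e$. The normalized forms $\omega_l$ extend holomorphically over the chart. Put $n_e=(\int_{\gamma_e}\omega_l)_l\in\Z^g$. The period matrix is $\Omega=\Omega^0+\sum\tau_en_en_e^T$, with $\Omega^0$ holomorphic on the chart and $\Im\Omega^0(0)$ positive definite on the common kernel of the $n_e^T$. Therefore
\[
\Im\Omega\asymp Y:=I+\sum\Im(\tau_e)\,n_en_e^T\quad\text{as quadratic forms, and}\quad\Im\Omega-Y=O(1).
\]
The chart also carries a holomorphic family of connections on $K$, logarithmic at the nodes. Indeed, these exist locally on the total space, and the obstruction to gluing them is a section of the line bundle $R^1\pi_*K$ that vanishes on the smooth fibers. Let $\nabla^\phi$ be the family with $p(\nabla^\phi)(A_l)=0$ for all $l$, and put $\nu_l=p(\nabla^\phi)(B_l)/2\pi i$. The mean of $\nabla^\phi$ on a collar is $\phi(\gamma_e)$. Integrating across the collars and using the bilinear relations gives
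\begin{equation}\label{eq:nu}
\nu=\nu^0+\sum_e\phi(\gamma_e)\,\tau_e\,n_e,\qquad E=\pi^2\,\bar\nu^T(\Im\Omega)^{-1}\nu,
\end{equation}
with $\nu^0$ holomorphic on the chart.

\begin{lemma}\label{lemma:bounded}
The vector $\xi=-(\Im\Omega)^{-1}\Im\nu$ is bounded, and $\nabla_X=\nabla^\phi-2\pi i\sum\xi_l\omega_l$.
\end{lemma}

\begin{proof}
The formula holds because $\xi$ and $\nu+\Omega\xi$ are real. The vector $\xi'=-Y^{-1}\sum\phi(\gamma_e)\Im(\tau_e)n_e$ is a weighted least squares solution of the fixed system $\xi_l=0$, $n_e\cdot\xi=-\phi(\gamma_e)$. By Cramer's rule and the Cauchy--Binet formula, it is a convex combination of the solutions of the nonsingular square subsystems. So $\xi'$ is bounded. Finally $(\Im\Omega)(\xi-\xi')=O(1)$, and $(\Im\Omega)^{-1}$ is bounded.
\end{proof}

Thus $\nabla_X$ subconverges along any sequence tending to $X_0$. By compactness of $\Mbar_{g,n}$, there is an integer $N_0=N_0(a)$ that bounds all limits of $|\phi_X(\gamma_e)|$. Let $H_v$ be the logarithm of the flat length of a fixed nonzero tangent vector at an unmarked point of the core $v$. If $v$ lies on the $z$-side of $e$ and $v'$ on the $w$-side, the lemma gives
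\begin{equation}\label{eq:height}
H_v-H_{v'}=\phi_X(\gamma_e)L_e+O(1).
\end{equation}

\section{A family of thick parts}\label{S:barrier}

This section constructs exhaustion functions of $\cM_{g,n}$ that increase when any node is pinched, and that are asymptotically plurisuperharmonic.

\begin{proposition}\label{prop:barrier}
There are smooth $\Mod$-invariant functions $\rho_R$ on $\cT$, for $R\ge1$, each an exhaustion of $\cM_{g,n}$, with $\rho_R=O(\sqrt R)$ on compact sets and with the following properties. Suppose $R_j\to\infty$, $\rho_{R_j}(X_j)=R_j$, and $X_j\to X_0$ in $\Mbar_{g,n}$. Then $X_0$ is singular, and along a subsequence:
\begin{enumerate}
\item The quadratic differentials $Q_j=\partial\rho_{R_j}(X_j)$ converge in the direct image of $K^2(P)$. On each collar their means $q_e$ have a positive limit, and $\Im q_e=O(|t_e|)$.
\item If tangent vectors $\zeta_j$ at $X_j$ converge to $\zeta$, then $\limsup\Levi\rho_{R_j}(\zeta_j)<0$, unless $\zeta$ is \emph{degenerate}. This means that $\zeta_x=0$, and that $\sum r_e\zeta_e=0$ for all integers $|r_e|\le N_0$ such that $\sum r_eL_e$ is bounded.
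\end{enumerate}
\end{proposition}

Call a real function $f$ on the locus of smooth curves in a chart \emph{tame} if its derivatives of each positive order in the logarithmic frame are bounded, and $\Im(t_e\partial_{t_e}f)=O(|t_e|)$ for all $e$. The \emph{weight} of a metric on a line bundle is $-\log\|s\|$ for a local generator $s$.

\begin{lemma}\label{lemma:metric}
Let $B$ be the space $\Mbar_{g-1,n+2}$ or the product $\Mbar_{g_1,n_1+1}\times\Mbar_{g_2,n_2+1}$ parametrizing a boundary divisor, and let $\psi',\psi''$ be the cotangent lines at the two points to be glued. Over the interior of $B$, the bundle $\psi'+\psi''$ has a metric whose curvature dominates a K\"ahler form of $B$, and whose weight $\chi$ in each chart is tame and satisfies
\[
\chi=-\sum c_eL_e+O(1),\qquad t_e\partial_{t_e}\chi=c_e/2+O(|t_e|)
\]
for some functions $0\le c_e\le1/(4N)$.
\end{lemma}

\begin{proof}
Consider $\Mbar_{h,m}$ with sections $y_1,\dots,y_m$, and let $\ell=2h-2+m$. The bundle $\cL=K(\sum y_i-\ell y_1)$ has relative degree zero, and the inverse Deligne pairing $\cP=\pair{\cL,\cL}^{-1}$ has class $\ell^2\psi_1-\kappa_1$. Let $\varphi$ be the weight of its canonical metric in a chart. We use two known facts.

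First, $\varphi-C\,(\Im\nu)^T(\Im\Omega)^{-1}\Im\nu$ is pluriharmonic for a universal $C>0$, where $\nu$ lifts the Abel--Jacobi image of $\cL$ \cite{Hain,BHJ}. Up to sign, we may take the vector $\nu$ of Section \ref{S:charts} for an integral framing of type $(\ell-1,-1,\dots,-1)$.

Second, over a curve the metric extends continuously to $\pair{\cL',\cL'}^{-1}$, where $\cL'$ is the twist of $\cL$ by a vertical divisor that has degree zero on all components of fibers \cite[Theorem 2.2]{HJ}. Take the curve transverse to a boundary divisor at a general point. If the node is nonseparating, then $\cL'=\cL$. If $\cL$ has degrees $\pm r$ on two components, then $\pair{\cL',\cL'}=\pair{\cL,\cL}+r^2[\mathrm{pt}]$, so that $\varphi=r^2\log|t|+O(1)$. In both cases $\varphi$ is bounded above along the curve.

For $\xi'\in\R^g$ put $\varphi_{\xi'}=\varphi-C(\xi'-\xi)^T\Im\Omega\,(\xi'-\xi)$, with $\xi$ as in Lemma \ref{lemma:bounded}. This function is single-valued, quadratic in $\xi'$, pluriharmonic by the first fact, and at most $\varphi$. By the second fact it has the form $-\sum c_e(\xi')L_e+\Re(\text{holomorphic on the chart})$ with $c_e(\xi')\ge0$. At each point $\varphi$ agrees to first order with $\varphi_{\xi'}$ for $\xi'=\xi$, and $\xi$ is bounded. So $\varphi$ is plurisubharmonic and satisfies the two displayed formulas with bounded $c_e\ge0$. Its logarithmic derivatives are polynomials in $\xi$, in $(\Im\Omega)^{-1}$, and in bounded functions. Hence $\varphi$ is tame.

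The class $\kappa_1$ is ample and the $\psi_i$ are nef \cite[Chapter XIV]{ACG}. Apply the above at the two points to be glued. For small rational $\epsilon>0$, the class
\[
\psi'+\psi''-\epsilon\,(\cP'/\ell'^2+\cP''/\ell''^2)
\]
is then ample on $B$. Give it a smooth orbifold metric of positive curvature, and combine this with the canonical metrics on $\cP'$ and $\cP''$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:barrier}]
We attach two functions to each simple closed curve $\gamma$, equivariantly under $\Mod$. Both are built with a partition of unity for a finite atlas of $\Mbar_{g,n}$, averaging over automorphisms of the charts.

The first is a function $\lambda_\gamma\ge0$ that vanishes unless $\gamma$ is very short. In each chart we require $\lambda_\gamma-L_e$ to extend smoothly if $\gamma=\gamma_e$, and $\lambda_\gamma$ to extend smoothly otherwise. Near any point, at most $N$ of the $\lambda_\gamma$ are nonzero.

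The second, $u_\gamma$, is defined where $\gamma$ is short. The normal bundle of the divisor where $\gamma$ is pinched is dual to $\psi'+\psi''$, so Lemma \ref{lemma:metric} gives it a norm. A chart with $\gamma=\gamma_e$ identifies a neighborhood of $\{t_e=0\}$ with part of this bundle, and $-\log\|\cdot\|$ becomes $L_e-\chi$. Two such identifications differ by $O(|t_e|)$ in logarithmic coordinates, together with their derivatives. Since $\chi$ is tame, the same is true of the resulting functions. Patching them gives a tame function $u_\gamma$ that agrees with each $L_e-\chi$ up to $O(|t_e|)$, together with two derivatives. With $m=\max_\gamma\lambda_\gamma$, we have
\begin{equation}\label{eq:ubound}
\lambda_\gamma-O(1)\le u_\gamma\le\lambda_\gamma+m/4+O(1).
\end{equation}

Next define a symmetric concave function on $\R^N$ by
\[
\Phi(\lambda)=\sum_i\lambda_i-\sum_{r,r'\in\{0,\dots,N_0\}^N}\log\big(e^{-r\cdot\lambda}+e^{-r'\cdot\lambda}\big).
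\]
Its first and second derivatives are bounded, and its first partial derivatives are at least $1$. We evaluate it on the nonzero $\lambda_\gamma$, padded with zeroes. Let $\beta_0$ be a cutoff function on $\R$ that equals $1$ near $+\infty$, with $\beta_0(\lambda_\gamma)$ supported where $u_\gamma$ is defined. For a small constant $\epsilon>0$, set
\[
\rho_R=\sqrt R\,\log\Big(1+\sum_\gamma\beta_0(\lambda_\gamma)\,e^{u_\gamma/\sqrt R}\Big)+\epsilon\,\Phi .
\]
This is an exhaustion, and it is $O(\sqrt R)$ on compact sets. Where $\rho_R=R$ and $R$ is large we have $m\asymp R$, so $X_0$ is singular.

By \eqref{eq:ubound}, the term $1$ and the terms with $\lambda_\gamma\le m/2$ form a fraction $O(e^{-c\sqrt R})$ of the sum, for some $c>0$. They contribute $o(1)$ to the first two derivatives of $\rho_R$. The remaining curves $\gamma$ are nodes of $X_0$. So up to $o(1)$, the first two derivatives of $\rho_R-\epsilon\Phi$ are convex combinations of those of the functions $L_e-\chi$. (The additional term in the second derivative carries a factor $R^{-1/2}$.)

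In particular $Q_j$ is bounded, and $\limsup\Re(t_e\partial_{t_e}\rho_R)\le-\epsilon/2$. Also $\rho_R$ is a function of boundedly many tame functions, with bounded partial derivatives, so $\Im(t_e\partial_{t_e}\rho_R)=O(|t_e|)$. By \eqref{eq:mean} this proves (1).

For (2), the Levi form of $\rho_R-\epsilon\Phi$ on $\zeta_j$ is at most $-c|\zeta_x|^2+o(1)$. The Levi forms of the $\lambda_\gamma$ are smooth on the chart, so they contribute at most $C\epsilon|\zeta_x|^2+o(1)$. Here $c,C>0$ are uniform, and we choose $\epsilon<c/C$. What remains is the Hessian of $\Phi$ applied to $\partial\lambda(\zeta_j)$, which is nonpositive. This settles the case $\zeta_x\ne0$. If $\zeta_x=0$, then $\partial\lambda_{\gamma_e}(\zeta_j)\to-\zeta_e/2$. When $(r-r')\cdot\lambda$ is bounded, the term of $\Phi$ indexed by $(r,r')$ contributes at most a negative constant times $|(r-r')\cdot\partial\lambda(\zeta_j)|^2$. If $\zeta$ is not degenerate, one of these terms has a negative limit.
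\end{proof}

\section{The index estimate}\label{S:index}

By Proposition \ref{prop:barrier}(1), $R$ is a regular value of $\rho_R$ when $R$ is large. Put $\cT_R=\{\rho_R\le R\}$.

\begin{proposition}\label{prop:index}
Suppose $d(a)\ge2$, and let $E_0>0$. The following holds for all sufficiently large $R$ and all framings $\phi$ of type $a$. If $X\in\partial\cT_R$ satisfies $E(X)\le E_0$ and $dE=-\Lambda\,d\rho_R$ with $\Lambda>0$, then the Hessian of $E|_{\partial\cT_R}$ at $X$ has at least $d(a)-1$ negative eigenvalues.
\end{proposition}

The proof occupies this section. Suppose there is a sequence of counterexamples $(X_j,\phi_j)$ with $R_j\to\infty$. We may assume that $X_j$ converges to a singular curve $X_0$, and that Proposition \ref{prop:barrier} applies. Put $\beta=\alpha/\Lambda$. By Lemma \ref{lemma:variation}, the critical point equation is
\begin{equation}\label{eq:critical}
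D\beta=Q .
\end{equation}

\subsection{The shape of the limit}
Since $\|\alpha\|^2\le E_0$, Lemma \ref{lemma:bounded} lets us assume that the connections $D$ converge. We denote the limit by $D$ as well. On the collar $e$, let $f_e$ be the mean of $\beta$, and let
\begin{equation}\label{eq:theta}
\theta_e=\phi_X(\gamma_e)+\Lambda f_e
\end{equation}
be the mean of $D$. We have $2\pi L_e|\Lambda f_e|^2\le E_0$, so $\Lambda f_e\to0$, and $\kappa_e=\lim\theta_e$ is real with $|\kappa_e|\le N_0$. Name the two branches so that $\kappa_e\ge0$. Taking means in $D\alpha=\Lambda Q$ gives $-\theta_e\Lambda f_e=\Lambda q_e+O(|t_e|)$. Hence
\[
\Lambda\to0 .
\]

Let $M_v$ be $1$ plus the supremum norm of $\beta$ on the core $v$. Call $v$ \emph{low} if $M_v$ is bounded, and \emph{high} if $M_v\to\infty$. Equation \eqref{eq:critical} is a linear differential equation with bounded coefficients along the collars, so $\beta/M_v$ is locally bounded on $X_v$ away from the nodes. On a low component, $\beta$ converges to a form $\beta_v$ with $D\beta_v=Q$. On a high component, $\beta/M_v$ converges to a nonzero parallel form that is holomorphic at the marked points. So every $p_i$ on a high component has $a_i\in\Z_{\ge0}$. Since $d(a)>0$, there is a low component.

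\begin{lemma}\label{lemma:shape}
Let $e$ be a node, with $v$ on the $z$-side and $v'$ on the $w$-side. Then $\kappa_e$ is an integer, $v$ is high, and
\begin{equation}\label{eq:ratio}
\log M_v-\log M_{v'}=\kappa_eL_e+O(1).
\end{equation}
If $v'$ is high, then $\beta=b\,dz/z$ satisfies $|b|\asymp M_v|z|^{\kappa_e}$ on the whole collar. If $v'$ is low, the same holds on the part $|w|\le r_0$, for some fixed $r_0>0$; moreover $\kappa_e\ge1$, and $\beta_{v'}$ has a pole of order exactly $\kappa_e+1$ at $e$.
\end{lemma}

\begin{proof}
We first solve \eqref{eq:critical} on one collar, dropping the subscript $e$. Let $G$ be the exponential of the primitive of $(\eta-\theta)\,dz/z$ with mean zero. The functions $G^{\pm1}$ are bounded, with means $1+O(|t|)$. If $b=G\sum c_lz^l$, then $(l-\theta)c_l$ is the $l$th Laurent coefficient of $Q/G$. Put $A=|c_\kappa|$, with the convention that $c_\kappa=0$ if $\kappa\notin\Z$. We obtain
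\begin{equation}\label{eq:collar}
b=G\,(c_\kappa z^\kappa+O(1)),\qquad(\kappa-\theta)A=O(1),\qquad-\theta c_0=q+O(|t|).
\end{equation}
It follows that $M_v\asymp1+A$ and $M_{v'}\asymp1+A|t|^\kappa$. Also $f=c_0(1+O(|t|))+O(|t|)$, with a further error $O(A|t|^\kappa)$ if $\kappa>0$.

Put $\Psi_v=H_v-\log M_v$ and $\Delta=\Psi_v-\Psi_{v'}$. We estimate $\Delta$ from \eqref{eq:height} and \eqref{eq:theta} in three cases.

\emph{Case 1: $\kappa=0$.} Here $A\to\infty$, and $M_v\asymp M_{v'}\asymp A$. As $\Im q=O(|t|)$, we have $\theta=-\Re(q)/f+O(|t|)$. Hence
\[
\Delta=-\big(\Lambda+\Re(q)/|f|^2\big)L\,\Re f+O(1).
\]

\emph{Case 2: $\kappa>0$ and $A|t|^\kappa$ is bounded away from zero.} Then $\kappa\in\Z$, $v$ is high, and \eqref{eq:ratio} holds. Also $(\theta-\kappa)L\to0$, so
\[
\Delta=-\Lambda L\,\Re f+O(1).
\]

\emph{Case 3: $\kappa>0$ and $A|t|^\kappa\to0$.} Then $f$ tends to the negative number $-\lim q/\kappa$, and
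\[
\Delta\ge\Re(\theta)L-\log(1+A)-O(1).
\]
The right side tends to $+\infty$. This is clear if $A\le e^{\kappa L/2}$. Otherwise $(\theta-\kappa)L\to0$, and the right side is $-\log(A|t|^\kappa)-O(1)$.

In all three cases, and for either choice of $z$-side, $\Delta\to+\infty$ implies $\Re f<0$. We may assume that each difference $\Psi_v-\Psi_{v'}$ is bounded or tends to $\pm\infty$. Let $U$ be the set of components on which $\Psi$ stays within a bounded distance of its maximum. Consider the nodes joining $U$ to its complement, with $U$ on the $z$-side. Each has $\Re f_e<0$, while the $f_e$ sum to zero by Stokes' theorem. So there are no such nodes, and $U$ contains every component. Therefore Case 3 does not occur. In Cases 1 and 2 the assertions follow from \eqref{eq:collar}.
\end{proof}

A \emph{cluster} is a connected component of the union of the high components. Let there be $s$ clusters and $r$ low components. For a low component $v$, let $g_v$, $n_v$, $b_v$ be its genus, number of marked points and number of nodes. Each of its nodes $e$ joins it to a cluster $T(e)$. Since $X_0$ is connected,
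\begin{equation}\label{eq:graph}
\sum_{v\text{ low}}b_v\ge r+s-1 .
\end{equation}
The $a_i$ on $v$ sum to $2g_v-2+\sum_e(\kappa_e+1)$, which is a nonnegative integer. If $n_v=0$ this sum is zero, which forces $g_v=0$ and $b_v=1$, contradicting stability. So the low components, together with the individual marked points on high components, are the blocks of a partition as in the definition of $d(a)$. Thus
\begin{equation}\label{eq:defect}
\sum_{v\text{ low}}(n_v-1)\ge d(a).
\end{equation}

\subsection{A space of negative directions}
Let $\cQ$ be the space of quadratic differentials on the low components with at most simple poles at marked points and double poles at nodes. On any component of a stable curve, the coefficients of $(dz/z)^2$ at the nodes can be prescribed freely. So $\cQ$ is a quotient of $H^0(X_0,K^2(P))$, and $\cQ^*$ is a subspace of the logarithmic tangent space at $X_0$.

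Consider tuples $\sigma=(\sigma_v)$ of meromorphic $1$-forms on the low components, holomorphic away from the nodes. Say that $\sigma\in\cG^+$ if there are numbers $x_T$, one for each cluster, such that $\sigma_v-x_{T(e)}\beta_v$ has a pole of order at most $\kappa_e$ at each node $e$ of each $v$. Say that $\sigma\in\cG$ if these poles are at most simple. At such a node,
\begin{equation}\label{eq:leading}
D(w^{-l}\,dw/w)=\big((\kappa_e-l)\,w^{-l}+\dots\big)(dw/w)^2 .
\end{equation}
Since $D\beta_v=Q$ has only double poles, this shows that $\cQ\cap D\cG^+=D\cG$. Let $V\subset\cQ^*$ be the annihilator of $D\cG$.

\begin{lemma}\label{lemma:V}
We have $\dim V\ge d(a)-1$, and no nonzero element of $V$ is degenerate.
\end{lemma}

\begin{proof}
By Riemann--Roch, $\dim\cQ=\sum(3g_v-3+n_v+2b_v)$ and $\dim\cG\le s+\sum(g_v+b_v-1)$. So by \eqref{eq:graph} and \eqref{eq:defect},
\[
\dim V\ge\sum(n_v-2+b_v)-s\ge\sum(n_v-1)-1\ge d(a)-1 .
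\]

Let $\zeta\in V$ be degenerate. Since $\zeta_x=0$, its pairing with a quadratic differential is $-\pi$ times the sum of the means weighted by the $\zeta_e$. As $\zeta\in\cQ^*$, we have $\zeta_e=0$ at the nodes inside clusters. A form with simple poles on one low component lies in $\cG$, and its residues are arbitrary subject to summing to zero. By \eqref{eq:leading}, the number $\kappa_e\zeta_e$ is therefore the same for all nodes of that component.

Suppose that $e$ and $e'$ attach low components to the same cluster. Summing \eqref{eq:ratio} along a simple path in the cluster shows that $\kappa_eL_e-\kappa_{e'}L_{e'}+\sum\pm\kappa_{e''}L_{e''}$ is bounded, where the $e''$ lie inside the cluster. Degeneracy gives $\kappa_e\zeta_e=\kappa_{e'}\zeta_{e'}$. By connectedness, $\kappa_e\zeta_e$ has a single value $c$ at all nodes of low components. Finally $(\beta_v)\in\cG$, so
\[
0=\pair{Q,\zeta}=-\pi c\sum_e\lim q_e/\kappa_e .
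\]
Every term of the sum is positive, so $c=0$.
\end{proof}

It remains to approximate the elements of $V$ by vectors on which the Levi form of $E$ is negligible. For a $1$-form $\sigma$, let $|\sigma|_v$ be its supremum norm on the core $v$. For a quadratic differential $q$, let $|q|_v$ be its $L^1$ norm there. Choose $C_j\to\infty$ so slowly that $C_j^2\Lambda\to0$ and $C_j/M_v\to0$ for all high $v$, and put
\[
\|q\|_*=\sum_{v\text{ low}}|q|_v+C_j\sum_{v\text{ high}}|q|_v/M_v .
\]

\begin{lemma}\label{lemma:compact}
If $\sigma_j\in H^0(K_{X_j})$ and $\|D\sigma_j\|_*$ is bounded, then a subsequence of $\sigma_j$ converges on the low components to an element of $\cG^+$.
\end{lemma}

\begin{proof}
Let $m_j=\max_v|\sigma_j|_v/M_v$, and suppose first that $m_j$ is bounded. By \eqref{eq:ratio} and the maximum principle, $\sigma_j=O(M_v|z|^{\kappa_e})\,dz/z$ on each collar. So we may assume that $\sigma_j$ converges to $\sigma_v$ on each low component, and that $\sigma_j/M_v$ converges on each high component, locally uniformly away from the nodes. In the high case $|D\sigma_j|_v=o(M_v)$, so the limit is parallel and $\sigma_j/\beta$ tends to a constant $x_v$.

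By Lemma \ref{lemma:shape}, $\sigma_j/\beta$ is bounded and holomorphic on each collar, or on its part $|w|\le r_0$. Its mean can be computed at either end. So its limits on the two branches extend over the node and have the same value there. It follows that $x_v$ has a single value $x_T$ on each cluster, and that $\sigma_v/\beta_v$ takes the value $x_{T(e)}$ at $e$. This says that $(\sigma_v)\in\cG^+$.

Now suppose $m_j\to\infty$, and apply the above to $\sigma_j/m_j$. The limit is nonzero on some component, and each $\sigma_v$ is parallel. A nonzero parallel form on a low component has a pole of order exactly $\kappa_e+1$ at $e$. So $\sigma_v\ne0$ if and only if $x_{T(e)}\ne0$, for each node $e$ of $v$. By connectedness, every $\sigma_v$ is nonzero. But then every $a_i$ is a nonnegative integer, contradicting $d(a)>0$.
\end{proof}

\begin{lemma}\label{lemma:lift}
Every $\zeta\in V$ is a limit of tangent vectors $\zeta_j$ at $X_j$ such that
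\[
\pair{D\sigma,\zeta_j}=0\quad\text{and}\quad|\pair{\beta\sigma,\zeta_j}|=O(C_j\|\sigma\|)\qquad\text{for all }\sigma\in H^0(K_{X_j}).
\]
\end{lemma}

\begin{proof}
Since $\cQ\cap D\cG^+=D\cG$, we can extend $\zeta$ to a functional on $\cQ+D\cG^+$ that vanishes on $D\cG^+$. This space is finite-dimensional, so the functional is given by a smooth Beltrami differential $\zeta'$ supported in the low cores. Transport $\zeta'$ to $X_j$ by a smooth trivialization of the cores. We claim that there are $\epsilon_j\to0$ with
\[
|\pair{D\sigma,\zeta'}|\le\epsilon_j\|D\sigma\|_*\qquad\text{for all }\sigma\in H^0(K_{X_j}).
\]
Otherwise, along a subsequence, there would be $\sigma_j$ with $\|D\sigma_j\|_*$ bounded and $\pair{D\sigma_j,\zeta'}=1$. By Lemma \ref{lemma:compact}, $\zeta'$ would not annihilate $D\cG^+$.

By the Hahn--Banach theorem, there is a Beltrami differential $\zeta_j''$ supported in the cores that agrees with $\zeta'$ on every $D\sigma$, and is bounded by $\epsilon_j$ on the low cores and by $\epsilon_jC_j/M_v$ on the high cores. In particular it tends to zero uniformly. The vectors $\zeta_j=\zeta'-\zeta_j''$ have the required properties, since $|\beta|_v\le M_v$ and $|\sigma|_v=O(\|\sigma\|)$.
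\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:index}]
Apply Lemma \ref{lemma:lift} to a basis of $V$, and let $V_j$ be the span of the resulting vectors. The spaces $V_j$ converge to $V$. They are tangent to $\partial\cT_R$, because they annihilate $D\beta=\partial\rho_R$. By Lemma \ref{lemma:variation}, the Levi form of $E$ on unit vectors of $V_j$ is $O(\Lambda^2C_j^2)=o(\Lambda)$. By Lemma \ref{lemma:V} and Proposition \ref{prop:barrier}(2), the Levi form of $\rho_R$ on these vectors is eventually less than a negative constant. So the Levi form of $E+\Lambda\rho_R$ is negative definite on $V_j$ for large $j$.

The Hessian of $E|_{\partial\cT_R}$ is the restriction of the Hessian of $E+\Lambda\rho_R$. A real subspace of $V_j$ on which it is nonnegative contains no complex line, and so has dimension at most $\dim_\C V$. The Hessian therefore has at least $\dim_\C V\ge d(a)-1$ negative eigenvalues. This contradicts the choice of $X_j$.
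\end{proof}

\section{Proof of Theorem \ref{theorem:main}}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
We may assume $d(a)\ge2$. As $\cT$ is contractible, it suffices to show that any map of pairs $\iota:(B^m,\partial B^m)\to(\cT,\cY_\phi)$, where $B^m$ is a ball of dimension $m\le d(a)-2$, is homotopic rel boundary to a map into $\cY_\phi$. Choose $E_0$ with $E<E_0/4$ on the image. Then choose $R$ so large that the image lies in the interior of $\cT_R$ and Proposition \ref{prop:index} holds. The group $\Mod$ acts cocompactly on $\cT_R$. Fix an invariant Riemannian metric on $\cT$.

By Lemma \ref{lemma:variation}, $X\mapsto\phi_X$ is an equivariant submersion. By cocompactness, there is $\delta>0$ such that for each $X\in\cT_R$ with $E(X)\le\delta$, the segment from $\phi_X$ to $\phi$ lifts to a horizontal path in $\cT$ starting at $X$. These paths deform $\cT_R\cap\{E\le\delta\}$ into $\cY_\phi$, fixing the points of $\cY_\phi$. So it is enough to push $\iota$ into $\cT_R\cap\{E\le\delta\}$. We may take $\delta<E_0/4$ to be a regular value of $E|_{\partial\cT_R}$.

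The function $E$ need not be proper, so we perturb it. By cocompactness there is a smooth proper function $h\ge0$ on $\cT_R$ with bounded first and second derivatives, for instance a smoothing of word length in $\Mod$. On $\cT_R\cap\{E\ge\delta\}$ put
\[
F=\sqrt{E-\delta}+\epsilon h,\qquad W=\{F\le\tfrac34\sqrt{E_0}\}.
\]
The set $W$ is compact, and $E\le E_0$ on it. For small $\epsilon$, the image of $\iota$ lies in $W\cup\{E\le\delta\}$. Near $W\cap\{E=\delta\}$, neither $F$ nor its restriction to $\partial\cT_R$ has a critical point, and the descending flow enters $\{E\le\delta\}$.

The pairs $(X,\phi')$ with $X\in\cT_R$, $\phi'$ a framing of type $a$, and $\delta\le E_{\phi'}(X)\le E_0$ form a compact set modulo $\Mod$. So Propositions \ref{prop:descent} and \ref{prop:index} hold with uniform margins. The differential of $F$ is a positive multiple of $dE+O(\epsilon)$. At a critical point of $F|_{\partial\cT_R}$, the Hessian of this restriction is a positive multiple of $\operatorname{Hess}(E|_{\partial\cT_R})+O(\epsilon)$. Hence for small $\epsilon$, the differential of $F$ does not vanish on $W$, and each critical point of $F|_{\partial\cT_R}$ in $W$ at which $F$ increases in the inward direction has index at least $d(a)-1$. This remains true after a small perturbation that makes $F|_{\partial\cT_R}$ a Morse function.

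By Morse theory for manifolds with boundary, the union of $W$ with $\cT_R\cap\{E\le\delta\}$ is obtained from the latter set, up to homotopy, by attaching cells of dimension at least $d(a)-1$. Since $m<d(a)-1$, the map $\iota$ can be pushed off these cells.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Every block contains an index with $a_i\ge0$, so $d(a)$ is at least the number of negative $a_i$. A block containing $j\ge1$ indices with $a_i\notin\Z_{\ge0}$ has at least $\max(2,j)$ elements, and so contributes at least $j/2$ to the defect. This proves the two numerical criteria.

If $d\ge4$, then by Theorem \ref{theorem:main} the spaces $\cY_\phi$ are the connected components of the preimage of $\PH^k_\mu$ in $\cT$. Each is $(d-3)$-connected, and is therefore the orbifold universal cover of $\PH_\phi=\cY_\phi/\Mod[\phi]$.
\end{proof}

\section{Proof of Theorem \ref{theorem:twisted}}\label{S:twisted}

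We compare $\cZ_\phi$ with the contractible sets $\cN_\delta$ of Proposition \ref{prop:descent}. In the coordinates of Section \ref{S:charts}, a point $X_0\in\Tbar$ has a basis of neighborhoods $U_r=\{|x|<r,\ |t_e|<r\}$, in which the real parts of the $\tau_e$ are unrestricted.

\begin{lemma}\label{lemma:limit}
Let $X_j\in\cT$ converge to $X_0\in\Tbar$, and let $\phi_j$ be $k$-framings of type $a$ with $E_{\phi_j}(X_j)\to0$. Then for infinitely many $j$ we have $X_0\in\cZ_{\phi_j}$, and $|\phi_j(\gamma_e)|\le N_0$ at every node.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:bounded}, we may assume that $\nabla_{X_j}$ converges. On each component the limit has real winding numbers, so it is the connection of a flat metric. Since $\|\alpha\|\to0$, the difference $\phi_j-\phi_{X_j}$ tends to zero on each curve in a core. The $\phi_j$ take values in $\frac1k\Z$, so for large $j$ they agree with the limiting framing on every component. By \eqref{eq:height}, the function $H$ eventually decreases along every directed edge. So there is no directed cycle.
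\end{proof}

\begin{lemma}\label{lemma:local}
Let $X_0\in\cZ_\phi$, let $U$ be a neighborhood of $X_0$, and let $\delta>0$. Then $U\cap\cN_\delta$ is nonempty. Moreover, there are a neighborhood $U'\subset U$ of $X_0$ and $\delta'\in(0,\delta)$ such that the inclusion $U'\cap\cN_{\delta'}\to U\cap\cN_\delta$ is null-homotopic.
\end{lemma}

\begin{proof}
Put
\[
u(\tau)=\nu^0(0)+\sum_e\phi(\gamma_e)\tau_en_e,\qquad J(\tau)=\bar u^TY^{-1}u .
\]
Both $u$ and $Y$ are real affine functions of $\tau$, and $(u,Y)\mapsto\bar u^TY^{-1}u$ is convex. So $J$ is convex. By \eqref{eq:nu}, there is a constant $C$ such that on $U_r\cap\cT$,
\begin{equation}\label{eq:sandwich}
\sqrt E\le C(\sqrt J+r),\qquad\sqrt J\le C(\sqrt E+r).
\end{equation}

We claim that $\inf J=0$ on every $U_r\cap\cT$. The flat connections on the components of $X_0$ have winding numbers $\phi$, so together they form the value of $\nabla^\phi$ at $X_0$. Hence $\nu^0(0)$ vanishes on all cycles disjoint from the $\gamma_e$, and so lies in the complex span of the $n_e$. Since there is no directed cycle, there are real numbers $h_v$ whose differences $\Delta_e=h_v-h_{v'}$ have the same sign as $\phi(\gamma_e)$ whenever $\phi(\gamma_e)\ne0$. The boundary of each core is null-homologous, so $\sum\Delta_en_e=0$. For large $\lambda$, take $\tau_e=i\lambda\Delta_e/\phi(\gamma_e)$ on the directed edges, and $\tau_e=i\lambda^3$ on the others. Then $u=\sum u_en_e$, with $u_e=O(1)$ on the directed edges and $u_e=O(\lambda)$ on the others. Thus $J\le\sum|u_e|^2/\Im\tau_e=O(1/\lambda)$, proving the claim.

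It follows that $\{(x,\tau)\in U_r\cap\cT\mid J<r^2\}$ is nonempty and convex. By \eqref{eq:sandwich}, it lies in $U\cap\cN_\delta$ when $r$ is small. It contains $U_{r'}\cap\cN_{\delta'}$ when $r'$ and $\delta'$ are small enough in terms of $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:twisted}]
By the two lemmas, $\cZ_\phi$ is the intersection of the closures of the $\cN_\delta$ in $\Tbar$. In particular it is closed, and its points have $|\phi(\gamma_e)|\le N_0$.

Let $\Gamma\le\Mod$ be the level three subgroup. Then $\Tbar/\Gamma$ is a projective variety, finite over $\Mbar_{g,n}$, and $\Tbar\to\Tbar/\Gamma$ is a covering over each boundary stratum \cite{HK,HV}. Within each such stratum, consider the loci where every component carries a $k$-differential with prescribed orders, equal to $ka_i$ at $p_i$ and of absolute value at most $k(N_0+1)$ at the nodes. These are finitely many locally closed subvarieties, and $\cZ_\phi$ is a union of connected components of their preimages. Choose a triangulation of $\Tbar/\Gamma$ compatible with the strata and with these subvarieties. It lifts to a triangulation of $\Tbar$, whose simplicial metric is $\Gamma$-invariant and induces the usual topology. After barycentric subdivision, $\cZ_\phi$ is a full subcomplex. Its open simplicial neighborhood $\mathcal U$ deformation retracts onto it, and contains all points within some fixed distance of it.

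We claim that $\cN_\delta\subset\mathcal U$ for small $\delta$. Otherwise there are $X_j\notin\mathcal U$ with $E_\phi(X_j)\to0$. By compactness of $\Tbar/\Gamma$, we may assume that $g_jX_j\to X_0$ for some $g_j\in\Gamma$. By Lemma \ref{lemma:limit}, $X_0\in\cZ_{g_j\phi}$ for infinitely many $j$. Along these $j$ the distance from $X_j$ to $\cZ_\phi$ tends to zero, a contradiction. Fix such a $\delta$. In particular, $\cZ_\phi$ is nonempty.

Now let $\iota:S^m\to\cZ_\phi$ be continuous. Lemma \ref{lemma:local} holds uniformly over its compact image. Apply it $m$ times, triangulate $S^m$ finely, send each vertex to a nearby point of very small energy, and extend over the skeleta in turn. This produces maps $S^m\to\cN_\delta$ arbitrarily close to $\iota$. Since $\mathcal U$ is an absolute neighborhood retract, a sufficiently close one is homotopic to $\iota$ in $\mathcal U$. It is null-homotopic in $\cN_\delta\subset\mathcal U$ by Proposition \ref{prop:descent}. Retracting to $\cZ_\phi$ shows that $\iota$ is null-homotopic. So the simplicial complex $\cZ_\phi$ is contractible.
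\end{proof}

\end{document}
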